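\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\bf\large FREE SOLVABLE GROUPS: ONE-RELATOR QUOTIENTS\\ AND FIXED POINTS OF ENDOMORPHISMS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}\footnotetext{{\it 2020 Mathematics Subject Classification:} Primary 20F10, secondary 20F16, 20E36.}}

\begin{quotation}\small\noindent{\sc Abstract.}
For all $n\ge2$ and $d\ge3$, we construct an $n$-generator group with unsolvable word problem that is defined by a single relation in the variety of solvable groups of derived length at most $d$. This settles a problem of Kargapolov (Kourovka Notebook, Problem 3.16). We then apply the same encoding to free solvable groups of rank at least 15. In derived length at least 3, these groups have unsolvable twisted conjugacy problem. In derived length at least 4, no algorithm detects whether an IA-endomorphism has a non-trivial fixed point, although such algorithms exist for both free and free metabelian groups.
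\end{quotation}

\bigskip
\noindent{\bf 1. Introduction}
\bigskip

Throughout, $F=F_n$ is a free group of rank $n\ge2$, and $F=F^{(0)}\supset F^{(1)}\supset\dots$ is its derived series. The quotient $S_{n,d}=F/F^{(d)}$ is the free solvable group of derived length $d$. An endomorphism is called IA if it induces the identity on the abelianization. We write $\ncl r$ for the normal closure of $r$.

Fox calculus turns questions about $S_{n,d}$ into linear equations over the group ring of $S_{n,d-1}$. Shpilrain \cite{Sh} used this for $d=2$ to decide whether an IA-endomorphism has a non-trivial fixed point. His algorithm comes down to a divisibility test in a group ring. He also asked how far the analogy between free and free metabelian endomorphisms goes.

For three basic algorithmic problems, free and free metabelian groups behave alike. Fixed points can be detected in $F$ too, by work of Bogopolski and Maslakova \cite{BM} and of Mutanguha (see \cite{Lo}). The twisted conjugacy problem is solvable in $F$ \cite{BMMV,Lo}, and for IA-endomorphisms of $S_{n,2}$ \cite{VR}. The word problem is solvable in one-relator quotients of $F$ by Magnus \cite{Mag}, and in all quotients of $S_{n,2}$ by Hall \cite{H}. In this paper we show that all three problems become unsolvable between these two extremes.

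The oldest of the questions concerns one-relator quotients. Remeslennikov \cite{Re} found a group with unsolvable word problem that is finitely presented in the variety of solvable groups of length 5. Kharlampovich \cite{Kh} found a finitely presented solvable group of length 3 with the same property. These examples use many relations. Kargapolov's problem asks about the word problem for groups with a {\it single} defining relation in the variety of solvable groups of length $d\ge3$. It is Problem 3.16 in \cite{KN} and Problem (S2) in \cite{BMS}. Our main result answers it in every rank and derived length.

\head{Theorem 1.1.} For every $n\ge2$ and $d\ge3$, there is $r\in F_n$ such that the group $F_n/F_n^{(d)}\ncl r$ has unsolvable word problem.
\medskip

Neither bound can be lowered. The relator has the form $r=(c^2)^{1-T}$, where $c\in F^{(d-2)}$ and $T\in\Z F$. The word problem again leads to a divisibility test, but now in a group ring where the conjugates of $c$ are commuting involutions. We let them store a picture in the plane. The element $T$ moves along a zigzag path and checks that the picture is a computation of a Turing machine. Division by $1-T$ is then possible exactly when this walk is forced to stop.

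The use of involutions in wreath products to make a group ring element read a configuration comes from work on $\ell^2$-Betti numbers, notably that of Austin \cite{Au}. Grabowski \cite{Gr} used it to simulate Turing machines and to show that recognizing zero divisors can be undecidable. The encoding of computations by local rules in the plane is classical (see \cite{Ro}), and was applied to metabelian groups by Lohrey and Steinberg \cite{LS}.

We next turn to the groups $S_{n,d}$ themselves. Their conjugacy problem is solvable \cite{RS}. On the other hand, Umirbaev \cite{U} showed that the subgroup membership problem is unsolvable for free solvable groups of length at least 3; our Proposition 3.2 is in the spirit of his work.

\head{Theorem 1.2.} Let $d\ge3$ and $n\ge13$. The group $S_{n,d}$ has an IA-automorphism $\varphi$ such that no algorithm decides, given $u\in S_{n,d}$, whether $u=g\varphi(g)^{-1}$ for some $g\in S_{n,d}$.

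\head{Corollary 1.3.} For these $n$, $d$ and $\varphi$, the group $S_{n,d}\rtimes_\varphi\Z$ has unsolvable conjugacy problem.
\medskip

One step further along the derived series, both algorithms of \cite[Theorem 1.2]{Sh} cease to exist.

\head{Theorem 1.4.} Let $d\ge4$ and $n\ge15$. No algorithm decides whether a given IA-endomorphism of $S_{n,d}$ has a non-trivial fixed point. The same holds for non-trivial fixed points in the commutator subgroup.
\medskip

We have not tried to minimize the ranks in Theorems 1.2 and 1.4. Our argument leaves one derived length open.

\head{Problem.} Can non-trivial fixed points of IA-endomorphisms of $S_{n,3}$ be detected algorithmically?

\bigskip
\noindent{\bf 2. Preliminaries}
\bigskip

For a basis element $x$ of $F$, let $\partial_x$ be the left Fox derivation, so that $\partial_x(gh)=\partial_xg+g\,\partial_xh$. Let $\nabla g$ be the row of all the $\partial_xg$. We have
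$$g-1=\sum_x(\partial_xg)(x-1),\qquad \partial_x(\varphi(g))=\sum_y\varphi(\partial_yg)\,\partial_x(\varphi(y))$$
for every endomorphism $\varphi$; see \cite{Fox}.

For $r\in F$ and $u=\sum n_gg\in\Z F$, let $r^u$ be the product of the words $(grg^{-1})^{n_g}$, taken in some order. If $r$ lies in a normal subgroup $R$, this describes the left action of $\Z[F/R]$ on $R/R'$. Let $R^2$ be the subgroup generated by the squares of the elements of $R$. It contains $R'$. The following lemma is the usual description of the first homology of the Cayley graph of $F/R$, with coefficients in $\Z$ and in $\FF_2$.

\head{Lemma 2.1.} The map $\nabla$ induces a module isomorphism from $R/R'$ onto the set of rows $(v_x)\in\Z[F/R]^n$ with $\sum v_x(x-1)=0$. It also induces a module embedding of $R/R^2$ in $\FF_2[F/R]^n$.
\medskip

In particular, the image of $\nabla g$ in $\Z[F/R]^n$ depends only on $gR'$.

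\head{Lemma 2.2.} Let $G=S_{n,j}$, where $j\ge1$.

\noindent{\bf (i)} $G$ is torsion-free, and $\Z G$ and $\FF_2G$ have no zero divisors. Any two non-zero right ideals of $\Z G$ have non-zero intersection.

\noindent{\bf (ii)} If $\varphi$ is an IA-automorphism of $G$ and $u,u'\in G$, then every finite orbit of the permutation $a\mapsto u\varphi(a)u'$ is a single point.

\noindent{\bf (iii)} Two commuting elements of $G$ either both lie in $G^{(j-1)}$ or lie in a common cyclic subgroup.

\noindent{\bf (iv)} If $g\in F^{(j)}\setminus F^{(j+1)}$ is a word in two basis elements $x,y$, then $\partial_xg$ and $\partial_yg$ are non-zero in $\Z G$.

\head{Proof.} The group $G$ is residually torsion-free nilpotent \cite{Gru}. Ordering the factors of its isolated lower central series gives a two-sided invariant linear order on $G$. IA-automorphisms act trivially on these factors, and so preserve the order. This proves (ii) and the first sentence of (i). The second sentence is the Ore condition for solvable group rings without zero divisors \cite[Chapter 13]{P}. Part (iii) is due to Mal'cev \cite{Mal}. Part (iv) follows from (i), since $\nabla g\ne0$ and $(\partial_xg)(x-1)+(\partial_yg)(y-1)=0$. \hfill$\Box$
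\medskip

We now fix an unsolvable problem about pictures. Let $\N=\{0,1,\dots\}$ and $W=\{0,1,2\}\times\{0,1\}$. The {\it window} of a map $\omega$ at $p\in\Z^2$ is the map $q\mapsto\omega(p+q)$ on $W$. We shall define a finite alphabet $\Sigma$ and a set $\mathcal A\subset\Sigma^W$ of {\it allowed} windows. A map $\N^2\to\Sigma$ is {\it legal} if all its windows are allowed.

Take a Turing machine with unsolvable halting problem that works on a one-way infinite tape and never leaves it. The letters are the tape symbols, the pairs (state, tape symbol), a wall $\#$, and a letter $\diamond$ which the machine reads as a blank. A window is allowed if:

\smallskip
(a) its entry at $(1,1)$ is the next content of the middle one of the three cells $(0,0)$, $(1,0)$, $(2,0)$, with blanks written as ordinary blanks (for triples that never occur in a computation, prescribe a blank);

(b) if its entry at $(0,0)$ is $\#$, then so is its entry at $(0,1)$;

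(c) if its entry at $(0,0)$ is $\diamond$, then so is its entry at $(1,0)$;

(d) its entry at $(0,0)$ does not contain the halting state.
\smallskip

In addition, we attach to each letter a {\it mark} $(m_1,m_2,m_3)\in\{0,1\}^3$, and require:

\smallskip
(e) if the mark at $(0,0)$ is $(m_1,m_2,m_3)$, then the mark at $(1,0)$ is $(0,m_2,1-m_3)$ and the mark at $(0,1)$ is $(m_1,0,1-m_3)$.
\smallskip

The {\it correct} mark of $(i,j)\in\N^2$ has $m_1=1$ exactly when $i=0$, has $m_2=1$ exactly when $j=0$, and has $m_3\equiv i+j \pmod 2$. Each input of the machine gives a {\it seed} $\pi$. This is the pattern on an initial segment of the row $\N\times\{0\}$ consisting of $\#$, the initial configuration, and $\diamond$, all with correct marks. Call $\pi$ {\it extendable} if it extends to a legal map. The rows of such an extension are forced to be the successive configurations of the machine. Thus $\pi$ is extendable if and only if the machine does not halt, and we have:

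\head{Lemma 2.3.} No algorithm decides whether a seed is extendable.
\medskip

To an allowed window $\tau$ with mark $(m_1,m_2,m_3)$ at $(0,0)$, assign the step
$$\delta(\tau)=\begin{cases}(-1,1)&\text{if } m_3=0,\ m_1=0,\\ (0,1)&\text{if } m_3=0,\ m_1=1,\\ (1,-1)&\text{if } m_3=1,\ m_2=0,\\ (1,0)&\text{if } m_3=1,\ m_2=1.\end{cases}$$
A {\it picture} is a map $\omega:\Z^2\to\Sigma\cup\{*\}$, where $*$ is an extra symbol. The {\it walk} on $\omega$ starts at $(0,0)$. If it is at $p$ and the window $\tau$ at $p$ is allowed, it moves to $p+\delta(\tau)$. Otherwise it stops.

\head{Lemma 2.4.} If $\pi$ is extendable, then on some picture containing $\pi$ the walk never stops and never visits a point twice. If $\pi$ is not extendable, there is $k$ such that the walk makes fewer than $k$ steps on every picture containing $\pi$.

\head{Proof.} With correct marks, the walk follows the zigzag
$$(0,0),\ (0,1),\ (1,0),\ (2,0),\ (1,1),\ (0,2),\ (0,3),\ \dots,$$
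which visits each point of $\N^2$ once. This proves the first assertion.

On any picture containing $\pi$, the walk follows this zigzag until it stops. Indeed, once it has passed through a correctly marked diagonal $i+j=l$, condition (e) shows that the next diagonal is correctly marked. If there were arbitrarily long walks, compactness would give a picture containing $\pi$ whose windows at all points of $\N^2$ are allowed. \hfill$\Box$

\bigskip
\noindent{\bf 3. Proofs}

\head{Proof of Theorem 1.1.} Put $N=F^{(d-2)}$ and $\Gamma=F/N$. Choose $c\in N\setminus N^2$, and choose $a,b\in F$ whose images generate a subgroup $\Z^2$ of $\Gamma$. For $d=3$, one can take two basis elements as $a,b$, and $c=[a,b]$. For $d>3$, take $a,b$ with independent images in the last non-trivial derived subgroup of $\Gamma$, which is free abelian of infinite rank. We shall use the groups
$$H=F/N'\ncl{c^2},\qquad \bar H=F/N^2,\qquad B=N/N^2.$$
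Thus $\bar H$ is a quotient of $H$, and $\bar H/B=\Gamma$. By Lemma 2.1, some Fox derivative $\partial_xc$ has non-zero image in $\FF_2\Gamma$. The next lemma uses a filtration argument of the kind found in \cite{St}.

\head{Lemma 3.1.} If $\zeta\in\Z\bar H$ and $\zeta\,\partial_xc=0$, then $\zeta=0$.

\head{Proof.} Suppose that $\zeta\neq0$. After dividing by a power of 2, we may assume that its image in $\FF_2\bar H$ is non-zero. Let $\Delta$ be the augmentation ideal of $\FF_2B$, and let $I=\Delta\,\FF_2\bar H$. Since $B$ is residually a finite 2-group, $\bigcap\Delta^k=0$, and hence $\bigcap I^k=0$. So $\zeta$ represents a non-zero element of some $I^k/I^{k+1}$. This quotient is the free right $\FF_2\Gamma$-module $(\Delta^k/\Delta^{k+1})\otimes_{\FF_2}\FF_2\Gamma$. By Lemma 2.2(i), right multiplication by $\partial_xc$ is injective on it, a contradiction. \hfill$\Box$

\medskip\noindent{\it The relator.} For a large $\ell$, encode the letters $\sigma\in\Sigma$ by distinct strings $(\varepsilon_0(\sigma),\dots,\varepsilon_{\ell-1}(\sigma))$ of signs $\pm1$. We require that each code string begins with $+1$ and contains a $-1$. For $p=(i,j)\in\Z^2$ and $0\le\nu<\ell$, put
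$$g_p=a^{\ell i}b^j,\qquad c_{p,\nu}=(g_pa^\nu)\,c\,(g_pa^\nu)^{-1}.$$
In $H$, the elements $c_{p,\nu}$ commute and have square 1. Conjugation by any element congruent to $g_q$ modulo $N$ sends $c_{p,\nu}$ to $c_{p+q,\nu}$. By Lemmas 2.1 and 2.2(i), the images of the $c_{p,\nu}$ in $B$ are linearly independent. So they form a basis of an elementary abelian 2-group $C$, which we regard as a subgroup of both $H$ and $\bar H$.

A character $\chi:C\to\{\pm1\}$ places the string $(\chi(c_{p,\nu}))_\nu$ at each point $p$. Reading strings outside the code as $*$, we get a picture $\omega_\chi$. Every picture arises in this way. For a pattern $\tau:P\to\Sigma$ on a finite set $P\subset\Z^2$, put
$$e_\tau=\prod_{p\in P}\ \prod_{\nu=0}^{\ell-1}\bigl(1+\varepsilon_\nu(\tau(p))\,c_{p,\nu}\bigr).$$
Then $\chi(e_\tau)=2^{\ell|P|}$ if $\omega_\chi$ agrees with $\tau$ on $P$, and $\chi(e_\tau)=0$ otherwise. Fixing an order of the factors, we also regard $e_\tau$ as an element of $\Z F$. Define
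$$T=\sum_{\tau\in\mathcal A}e_\tau\,g_{\delta(\tau)},\qquad r=(c^2)^{1-T},\qquad G=F/F^{(d)}\ncl r.$$
For a seed $\pi$, let $z_\pi=(c^2)^{e_\pi}$. This word is computable from $\pi$. By Lemma 2.3, it suffices to show that $z_\pi=1$ in $G$ if and only if $\pi$ is not extendable.

\medskip\noindent{\it Suppose that $\pi$ is not extendable.} Each $e_\tau$ has a factor $1-c_{p,\nu}$, so $T$ maps to 0 in $\Z\Gamma$. Therefore $r\equiv c^2$ modulo $N'$. It follows that both $N'$ and $\ncl{c^2}$ map into the abelian group $G^{(d-1)}$. Hence $G^{(d-1)}$ is a left $\Z H$-module. It contains the element $c^2$, which is annihilated by $1-T$.

Take $k$ from Lemma 2.4. In $\Z H$ we have
$$e_\pi T^k=\sum_{\tau_1,\dots,\tau_k\in\mathcal A}\Bigl(e_\pi\prod_{i=1}^k g_{p_{i-1}}e_{\tau_i}g_{p_{i-1}}^{-1}\Bigr)\,g_{\delta(\tau_1)}\cdots g_{\delta(\tau_k)},$$
where $p_i=\delta(\tau_1)+\dots+\delta(\tau_i)$. The expression in parentheses belongs to $\Z C$. If a character $\chi$ did not vanish on it, then $\omega_\chi$ would contain $\pi$ and the walk on $\omega_\chi$ would make $k$ steps. This is impossible. Characters separate the elements of $\Z C$, so $e_\pi T^k=0$. Consequently
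$$e_\pi=e_\pi(1+T+\dots+T^{k-1})(1-T)$$
annihilates $c^2$. That is, $z_\pi=1$ in $G$.

\medskip\noindent{\it Suppose that $\pi$ is extendable,} and assume that $z_\pi=1$ in $G$. The words $c^2$, $r$ and $z_\pi$ lie in $R=N^2$, and $F^{(d)}\subset R'$. So $z_\pi R'$ belongs to the $\Z\bar H$-submodule of $R/R'$ generated by $rR'$. Since $\partial_x(c^2)=(1+c)\,\partial_xc$, Lemmas 2.1 and 3.1 give
\begin{equation}\label{div}
e_\pi(1+c)=u(1-T)(1+c)\quad\text{for some }u\in\Z\bar H.
\end{equation}

Choose $\chi$ so that $\omega_\chi$ is a picture as in the first part of Lemma 2.4. Extend $\chi$ to a character $B\to\{\pm1\}$. Form the induced right module $V=\Q_\chi\otimes_{\Q B}\Q\bar H$, and put $v=1\otimes1$. Then $V$ is the direct sum of the {\it lines} $\Q vg$, indexed by the elements of $\Gamma$.

The group $C$ acts on each line by a character. So at most one $e_\tau$ with $\tau\in\mathcal A$ is non-zero on a given line, and $T$ maps that line either to 0 or onto a line. In the second case $c$ acts trivially on the given line, because code strings begin with $+1$. Moreover, $vT^k$ spans $\Q vg_{p_k}$, where $p_k$ is the $k$th position of the walk on $\omega_\chi$. Thus the vectors $vT^k$, $k\ge0$, are non-zero and lie in distinct lines.

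For a vector $y$ in one of the lines, put $\mu(y)=\lambda$ if $yT^j=\lambda\,vT^k$ for some $j,k\ge0$ and $\lambda\ne0$. Put $\mu(y)=0$ if there is no such equality. This is well defined: a second equality $yT^{j'}=\lambda'vT^{k'}$ with $j'\ge j$ gives $\lambda vT^{k+j'-j}=\lambda'vT^{k'}$, and hence $\lambda=\lambda'$. The function $\mu$ is linear on each line, so it extends to a linear functional on $V$.

By construction, $\mu(v)=1$ and $\mu(yT)=\mu(y)$ for all $y\in V$. Also $\mu(yc)=\mu(y)$, since $c$ preserves every line and acts trivially on those where $\mu\ne0$. Therefore
$$\mu\bigl(vu(1-T)(1+c)\bigr)=0,\qquad \mu\bigl(ve_\pi(1+c)\bigr)=2\chi(e_\pi)\ne0.$$
This contradicts (\ref{div}) and proves Theorem 1.1. \hfill$\Box$
\bigskip

For the other theorems we need a statement about free metabelian groups. Let $E$ be the free group on $a_1,a_2,a_3,b_1,\dots,b_5$, and let $M=E/E''$.

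\head{Proposition 3.2.} There are $f_1,\dots,f_5\in\Z M$, and elements $w_\pi\in\Z M$ computable from the seed $\pi$, with the following properties.

\noindent{\bf (i)} If $\pi$ is not extendable, then $w_\pi=\sum_i(\partial_{b_i}m)f_i$ for some $m\in E''$.

\noindent{\bf (ii)} If $\pi$ is extendable, then $w_\pi\notin\sum_i\Z M f_i$.

\head{Proof.} Put $t=[a_1,a_3]$. For $p=(i,j)$, let $t_p=(a_1^ia_2^j)t(a_1^ia_2^j)^{-1}$. By Lemma 2.1, $M'$ is a torsion-free $\Z[M/M']$-module, so the $t_p$ are a basis of a free abelian group $A$. The retraction killing $a_3$ shows that $L=\langle a_1,a_2,t\rangle$ is the semidirect product of $A$ and $\langle a_1,a_2\rangle$.

Choose a large prime $q$, and identify $\Sigma$ with a subset of $\FF_q^*\setminus\{1\}$. Call a window $W\to\FF_q^*$ {\it bad} if its entry at $(0,0)$ lies in $\Sigma$ but the window is not allowed. Let $\Omega$ be the set of maps $\Z^2\to\FF_q^*$ without bad windows. A seed is extendable if and only if it is contained in an element of $\Omega$. Indeed, a legal map can be extended by 1 outside $\N^2$. Conversely, an element of $\Omega$ whose value at $(0,0)$ lies in $\Sigma$ is legal on $\N^2$, by induction on $i+j$.

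Evaluate elements of $\Z A$ modulo $q$ on maps $\omega:\Z^2\to\FF_q^*$, by setting $t_p=\omega(p)$. Let
$$f_1=q,\qquad f_2=a_1-1,\qquad f_3=a_2-1,\qquad f_4=t^{q-1}-1.$$
Let $f_5\in\Z A$ represent the indicator function of having a bad window at $(0,0)$. Let $k_\pi\in\Z A$ represent the indicator function of containing $\pi$; it can be found by interpolation. Put $J=\sum\Z Lf_i$ and
$$\lambda=(t-1)\prod_{i=1}^5(b_itb_i^{-1}-1),\qquad w_\pi=\lambda k_\pi.$$

{\bf (i)} The generator $1+J$ of $\Z L/J$ is fixed by $a_1$ and $a_2$. So it is annihilated by all translates of $f_4$ and $f_5$, as well as by $q$. The quotient of $\Z A$ by $q$ and the translates of $f_4$ is the ring of $\FF_q$-valued functions of $\omega$ that depend on finitely many coordinates. By compactness, there is a finite set of points such that every $\omega$ containing $\pi$ has a bad window at one of them. In that ring, $k_\pi$ therefore lies in the ideal generated by the translates of $f_5$. Hence $k_\pi=\sum u_if_i$ with $u_i\in\Z L$.

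Let $M_0=\langle a_1,a_2,a_3\rangle$, and let $h\in L$. The element $t$ fixes the coset $hM_0=M_0$. The element $b_itb_i^{-1}$ fixes $hb_iM_0$: since $M$ acts on $M'$ through its abelianization,
$$(hb_i)^{-1}(b_itb_i^{-1})(hb_i)=h^{-1}th\in M_0.$$
The factors of $\lambda$ commute, so $\lambda h(b_i-1)$ annihilates the coset $M_0$ in $\Z[M/M_0]$. It follows that
$$\sum_i\lambda u_i(b_i-1)\in\sum_{j=1}^3\Z M(a_j-1).$$
By Lemma 2.1, there is $m\in E''$ with $\partial_{b_i}m=\lambda u_i$ for all $i$. This proves (i).

{\bf (ii)} The group $L$ acts on the functions $\Omega\to\FF_q$, with $A$ acting by multiplication and $a_1,a_2$ by shifts. The constant function 1 is annihilated by $J$. It is not annihilated by $(t-1)k_\pi$, because $\pi$ is extendable and $1\notin\Sigma$. So $(t-1)k_\pi\notin J$.

A non-empty product of distinct elements $b_itb_i^{-1}$ is not in $M_0$. Indeed, the retraction onto $M_0$ sends it to a power of $t$, and it is not a power of $t$ since $M'$ is a torsion-free module. Hence the part of $w_\pi$ supported on $L$ is $-(t-1)k_\pi$. But for every element of $\sum\Z Mf_i$, the part supported on $L$ lies in $J$. \hfill$\Box$

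\head{Proof of Theorem 1.2.} Denote thirteen of the basis elements of $F$ by $x_1,x_2,x_3$ and $y_i,y_i'$, $1\le i\le5$. Put
$$X=\langle x_1,x_2,x_3\rangle,\qquad Y_i=\langle y_i,y_i'\rangle,\qquad S=S_{n,d},\qquad G=S_{n,d-1}.$$
Let $a_1,a_2,a_3$ be part of a free basis of $X^{(d-3)}$. Let $b_i$ belong to a free basis of $Y_i^{(d-3)}$, with $b_i=y_i$ if $d=3$. By the Kurosh subgroup theorem, these eight elements freely generate a free factor $E$ of $F^{(d-3)}$. So $M=E/E''$ is a subgroup of $G$. We have $\partial_{y_i}b_i\ne0$ in $\Z G$. This is clear for $d=3$, and follows from Lemma 2.2(iv) for $d>3$.

Let $\alpha$ be the automorphism of $F$ that acts on each $Y_i$ by $y\mapsto b_iyb_i^{-1}$ and fixes the other basis elements. It fixes $E$ pointwise. Let $K$ be its fixed point group in $G$. Then $K$ contains $M$ and the image of $X$.

Let $\bar Y_i$ be the image of $Y_i$ in $G$. The intersection $K\cap\bar Y_i$ is the centralizer of $b_i$ in $\bar Y_i$. Now $b_i\notin\bar Y_i^{(d-2)}$. Also $b_i$ is not a proper power in $\bar Y_i$: a root would lie in $\bar Y_i^{(d-3)}$, and $b_i$ is primitive in the abelianization of that group. By Lemma 2.2(iii),
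\begin{equation}\label{cent}
K\cap\bar Y_i=\langle b_i\rangle.
\end{equation}
Write $\nabla_i=(\partial_{y_i},\partial_{y_i'})$.

\head{Lemma 3.3.} If $g\in F$ and $\nabla_i(\alpha(g))=\nabla_ig$ over $\Z G$, then $\nabla_ig=\eta\,\nabla_ib_i$ for some $\eta\in\Z K$.

\head{Proof.} Write $b=b_i$ and $v=\nabla_ig$. Let $\sigma$ be the column with entries $y_i-1$ and $y_i'-1$, and let $\xi=v\sigma$. Consider the permutation $\beta(a)=\alpha(a)b$ of $G$, extended linearly. By the chain rule, the hypothesis reads
\begin{equation}\label{beta}
\beta(v)-v=\alpha(\xi)\,\nabla_ib.
\end{equation}
Multiply on the right by $\sigma$. Since $b\sigma=\alpha(\sigma)b$ and $(\nabla_ib)\sigma=b-1$, we get $\alpha(\xi)=\xi$. By Lemma 2.2(ii), $\xi\in\Z K$.

For $k\in K$ and $a\in\bar Y_i$ we have $\beta(ka)=kba$. By (\ref{cent}), the set of $\beta$-orbits in $K\bar Y_i$ is therefore $(K/\langle b\rangle)\times(\langle b\rangle\backslash\bar Y_i)$. Summing the coefficients in (\ref{beta}) over each orbit gives $[\xi]\otimes[\nabla_ib]=0$, where the brackets denote images in $\Z[K/\langle b\rangle]$ and $\Z[\langle b\rangle\backslash\bar Y_i]^2$.

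If $[\nabla_ib]=0$, then $\nabla_ib=(b-1)v'$ for some row $v'$. Multiplying by $\sigma$ and cancelling $b-1$ gives $v'\sigma=1$, which is impossible by augmentation. Hence $[\xi]=0$, that is, $\xi=\eta(b-1)$ with $\eta\in\Z K$.

Now $\beta(\eta\nabla_ib)-\eta\nabla_ib=\xi\nabla_ib$, so $v-\eta\nabla_ib$ is $\beta$-invariant. The retraction $G\to\bar Y_i$ turns $\beta$ into left multiplication by $b$. So $\beta$ has no finite orbits, and $v=\eta\nabla_ib$. \hfill$\Box$
\medskip

We return to Theorem 1.2. By Lemma 2.2(i), there are $\kappa\ne0$ and $h_1,\dots,h_5$ in $\Z G$, involving only the thirteen chosen generators, such that
$$(\partial_{y_i}b_i)\,h_i=f_i\,\kappa,\qquad 1\le i\le5.$$
Multiplying $\kappa$ and the $h_i$ on the right by a group element, we may assume that 1 is in the support of $\kappa$.

Choose a word $s\in F^{(d-1)}\setminus F^{(d)}$ in $x_1,x_2$. Let $\gamma$ be the endomorphism of $S$ that sends $y_i$ to $s^{h_i}y_i$ for each $i$ and fixes the other basis elements. It fixes $s$ and induces the identity on $G$. So it is an automorphism, whose inverse is obtained by changing the signs of the $h_i$. For all $g\in S$,
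$$\gamma(g)g^{-1}=s^{D(g)},\qquad\text{where }\ D(g)=\sum_i(\partial_{y_i}g)\,h_i\in\Z G,$$
since both sides are crossed homomorphisms that agree on the basis. Put
$$\varphi=\gamma\circ\alpha,\qquad u_\pi=s^{-w_\pi\kappa}.$$
By Lemma 2.3, it suffices to prove the following:
\begin{equation}\label{tw}
u_\pi\varphi(g)=g\ \text{ for some }g\in S\quad\Longleftrightarrow\quad\pi\text{ is not extendable.}
\end{equation}

If $\pi$ is not extendable, take $m$ from Proposition 3.2(i). Since $D(a_j)=0$ and $D(b_i)=f_i\kappa$, we have $D(m)=w_\pi\kappa$. As $\alpha(m)=m$, this gives $u_\pi\varphi(m)=m$.

Conversely, let $u_\pi\varphi(g)=g$. Differentiating gives, over $\Z G$,
\begin{equation}\label{grad}
\nabla g-\nabla(\alpha(g))=\bigl(D(\alpha(g))-w_\pi\kappa\bigr)\nabla s.
\end{equation}
Since $\nabla_is=0$, Lemma 3.3 yields $\nabla_i(\alpha(g))=\nabla_ig=\eta_i\nabla_ib_i$ with $\eta_i\in\Z K$. Thus $D(\alpha(g))=\sum\eta_if_i\kappa$. The $x_1$-component of (\ref{grad}) becomes
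$$\partial_{x_1}g-\alpha(\partial_{x_1}g)=\Bigl(\sum\eta_if_i-w_\pi\Bigr)\,\kappa\,\partial_{x_1}s.$$
Take the parts of both sides supported on $K$. On the left we get 0. On the right, the first and last factors lie in $\Z K$, so $\kappa$ is simply replaced by its part supported on $K$. That part is non-zero, and so is $\partial_{x_1}s$, by Lemma 2.2(iv). Hence $w_\pi=\sum\eta_if_i$. Taking the parts supported on $M$ gives $w_\pi\in\sum\Z Mf_i$. By Proposition 3.2(ii), $\pi$ is not extendable. \hfill$\Box$

\head{Proof of Corollary 1.3.} Let $\tau$ generate $\Z$, with $\tau g\tau^{-1}=\varphi(g)$. The conjugates of $\tau$ are exactly the elements $g\varphi(g)^{-1}\tau$ with $g\in S$. Now apply Theorem 1.2. \hfill$\Box$

\head{Proof of Theorem 1.4.} We keep the notation of the proof of Theorem 1.2, and prove the statement for $S_{n,d+1}$, where $d\ge3$. Let $z,z'$ be two further basis elements, and let $\mathcal Y$ be the set of the ten elements $y_i,y_i'$. Represent $u=u_\pi$ and the $\varphi(y)$, $y\in\mathcal Y$, by words in the first thirteen generators.

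For each $y\in\mathcal Y\cup\{z'\}$, choose a word $m_y\in F^{(d)}\setminus F^{(d+1)}$ in $x_1$ and $y$. Write $m=m_{z'}$. Let $\Phi$ be the endomorphism of $F$ given by
$$\Phi(y)=\varphi(y)\,z\,m_y\,z^{-1}\qquad(y\in\mathcal Y)$$
and fixing the other basis elements. It induces $\varphi$ on $S$. Put
$$U=u\,m\,y_1'\,m\,y_1'^{-1},\qquad \psi_\pi(g)=U\Phi(g)U^{-1}.$$
Then $\psi_\pi$ induces an IA-endomorphism of $S_{n,d+1}$, computable from $\pi$.

\medskip\noindent{\it Suppose that $\pi$ is not extendable.} By (\ref{tw}), $U\Phi(g)=gm'$ for some $g\in F$ and $m'\in F^{(d)}$. Since $\Phi(m)=m$,
$$\psi_\pi(gmg^{-1})=g\,m'mm'^{-1}g^{-1}\equiv gmg^{-1}\pmod{F^{(d+1)}}.$$
So $\psi_\pi$ has a non-trivial fixed point in the commutator subgroup.

\medskip\noindent{\it Suppose that $\pi$ is extendable,} and let $U\Phi(g)\equiv gU$ modulo $F^{(d+1)}$. We show that $g\in F^{(d+1)}$. Differentiating gives, over $\Z S$,
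\begin{equation}\label{fix}
u\,\nabla(\Phi(g))-\nabla g=(g-1)\nabla U.
\end{equation}
Let $\theta$ be the permutation $a\mapsto u\varphi(a)$ of $S$, extended linearly. By (\ref{tw}) and Lemma 2.2(ii), all its orbits are infinite. Since $u\varphi(g)=gu$ in $S$, left multiplication by $g$ commutes with $\theta$, and so permutes these orbits.

We first prove that $g=1$ in $S$. The $z'$-component of (\ref{fix}) is
$$\theta(\partial_{z'}g)-\partial_{z'}g=(g-1)\,\zeta,\qquad\text{where }\ \zeta=u(1+y_1')\,\partial_{z'}m.$$
Hence the image of $\zeta$ in the free abelian group on the $\theta$-orbits is $g$-invariant.

The support of $\zeta$ consists of the elements $ua$ and $uy_1'a$, where $a\in\langle x_1,z'\rangle$ runs over the support of $\partial_{z'}m$. It is non-empty by Lemma 2.2(iv). Its elements lie in distinct orbits. To see this, let $\rho$ be the retraction of $S$ killing $x_2,y_1,\dots,y_5$. It kills $s$ and all the $b_i$, so $\rho\varphi=\rho$ and $\rho(u)=1$. Thus $\rho$ is constant on $\theta$-orbits, while it sends the elements of the support to the distinct elements $a$ and $y_1'a$.

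It follows that $g$ permutes the finitely many orbits meeting the support of $\zeta$. Fix one $a$ as above. For some $k\ge1$ and some integers $j,j'$, we have
$$g^k\,ua=\theta^j(ua),\qquad g^k\,uy_1'a=\theta^{j'}(uy_1'a).$$
On $G$, the map $\theta$ induces $\alpha$, which fixes $a$. So the first equality gives $g^k=1$ in $G$, and the second then gives $\alpha^{j'}(y_1')=y_1'$ in $G$. But $y_1'\notin K$ by (\ref{cent}), so $j'=0$ by Lemma 2.2(ii). Hence $g^k=1$ in $S$, and therefore $g=1$ in $S$.

The right-hand side of (\ref{fix}) now vanishes. By the chain rule, the row $v=(\partial_yg)_{y\in\mathcal Y}$ satisfies
$$v=u\,\varphi(v)\,(J_0+J_1).$$
Here $J_0$ is the matrix of derivatives of the words $\varphi(y)$ with respect to $\mathcal Y$, and $J_1$ is diagonal with non-zero entries $\varphi(y)\,z\,\partial_ym_y$. Grade $\Z S$ by the exponent sum of $z$. The map $\varphi$ preserves degrees, $u$ and $J_0$ have degree 0, and $J_1$ has degree 1. Since $\Z S$ has no zero divisors, comparing the terms of highest degree gives $v=0$.

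For each basis element $x\notin\mathcal Y$, equation (\ref{fix}) now reduces to $\theta(\partial_xg)=\partial_xg$. As $\theta$ has no finite orbits, $\partial_xg=0$. Thus $g\in F^{(d)}$ and $\nabla g=0$ over $\Z S$. By Lemma 2.1, $g\in F^{(d+1)}$.

So $\psi_\pi$ has no non-trivial fixed point when $\pi$ is extendable, and has one in the commutator subgroup otherwise. Lemma 2.3 completes the proof. \hfill$\Box$

\begin{thebibliography}{99}\small

\bibitem{Au} T. Austin, {\it Rational group ring elements with kernels having irrational dimension}, Proc. London Math. Soc. {\bf 107} (2013), 1424--1448.

\bibitem{BMS} G. Baumslag, A. G. Myasnikov, V. Shpilrain, {\it Open problems in combinatorial group theory}, Contemp. Math. {\bf 296} (2002), 1--38; online version at {\tt shpilrain.ccny.cuny.edu/gworld/problems}.

\bibitem{BMMV} O. Bogopolski, A. Martino, O. Maslakova, E. Ventura, {\it The conjugacy problem is solvable in free-by-cyclic groups}, Bull. London Math. Soc. {\bf 38} (2006), 787--794.

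\bibitem{BM} O. Bogopolski, O. Maslakova, {\it An algorithm for finding a basis of the fixed point subgroup of an automorphism of a free group}, Internat. J. Algebra Comput. {\bf 26} (2016), 29--67.

\bibitem{Fox} R. H. Fox, {\it Free differential calculus I}, Ann. of Math. {\bf 57} (1953), 547--560.

\bibitem{Gr} \L. Grabowski, {\it Vanishing of $\ell^2$-cohomology as a computational problem}, Bull. London Math. Soc. {\bf 47} (2015), 233--247.

\bibitem{Gru} K. W. Gruenberg, {\it Residual properties of infinite soluble groups}, Proc. London Math. Soc. {\bf 7} (1957), 29--62.

\bibitem{H} P. Hall, {\it On the finiteness of certain soluble groups}, Proc. London Math. Soc. {\bf 9} (1959), 595--622.

\bibitem{Kh} O. G. Kharlampovich, {\it A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 45} (1981), 852--873.

\bibitem{KN} E. I. Khukhro, V. D. Mazurov (eds.), {\it Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

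\bibitem{Lo} A. D. Logan, {\it The conjugacy problem for ascending HNN-extensions of free groups}, arXiv:2209.04357.

\bibitem{LS} M. Lohrey, B. Steinberg, {\it Tilings and submonoids of metabelian groups}, Theory Comput. Syst. {\bf 48} (2011), 411--427.

\bibitem{Mag} W. Magnus, {\it Das Identit\"atsproblem f\"ur Gruppen mit einer definierenden Relation}, Math. Ann. {\bf 106} (1932), 295--307.

\bibitem{Mal} A. I. Mal'cev, {\it On free soluble groups}, Dokl. Akad. Nauk SSSR {\bf 130} (1960), 495--498.

\bibitem{P} D. S. Passman, {\it The algebraic structure of group rings}, Wiley, 1977.

\bibitem{Re} V. N. Remeslennikov, {\it An example of a group finitely presented in the variety $\mathfrak A^5$ with unsolvable word problem}, Algebra i Logika {\bf 12} (1973).

\bibitem{RS} V. N. Remeslennikov, V. G. Sokolov, {\it Some properties of a Magnus embedding}, Algebra i Logika {\bf 9} (1970).

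\bibitem{Ro} R. M. Robinson, {\it Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. {\bf 12} (1971), 177--209.

\bibitem{Sh} V. Shpilrain, {\it Fixed points of endomorphisms of a free metabelian group}, Math. Proc. Cambridge Philos. Soc. {\bf 123} (1998); arXiv:math/9605206.

\bibitem{St} R. Strebel, {\it Homological methods applied to the derived series of groups}, Comment. Math. Helv. {\bf 49} (1974), 302--332.

\bibitem{U} U. U. Umirbaev, {\it Occurrence problem for free solvable groups}, Algebra and Logic {\bf 34} (1995), 112--124.

\bibitem{VR} E. Ventura, V. A. Roman'kov, {\it The twisted conjugacy problem for endomorphisms of metabelian groups}, Algebra and Logic {\bf 48} (2009), 89--98.

\end{thebibliography}

\end{document}
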